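\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Asm}{\mathbf{Asm}}
\newcommand{\cAsm}{\mathbf{cAsm}}
\newcommand{\Poly}{\mathbf{PolyCpx}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Fin}{\mathbf{Fin}_*}
\newcommand{\op}{\mathrm{op}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\initial}{\varnothing}
\newcommand{\cyl}[1]{\langle #1\rangle}
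\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\begin{abstract}
Zakharevich showed that deloopings and cofibers in scissors congruence $K$-theory are represented by simplicial polytope complexes. We show that they, and all other homotopy colimits, are represented by ordinary polytope complexes. We deduce that $K$-theory is an equivalence between the homotopy theory of polytope complexes (or of assemblers) and that of connective spectra. We also prove that every connective spectrum with countable homotopy groups is the scissors congruence spectrum of the Cantor set under a free minimal action of a countable group.
\end{abstract}

\title{Polytope Complexes Model All Connective Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper builds on the work of Zakharevich \cite{Z1,Z2}, who defined polytope complexes and their $K$-theory. A polytope complex $\C$ records how certain objects can be cut up and moved around, and $K(\C)$ is a connective spectrum whose $\pi_0$ is the resulting scissors congruence group. The main theorems of \cite{Z2} give formulas for the delooping of $K(\C)$ and for the cofiber of the map induced by a morphism $g:\C\to\D$. These are the $K$-theories of the bar constructions $[n]\mapsto \C^{\vee n}$ and $[n]\mapsto\D\vee\C^{\vee n}$.

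The answers are thus simplicial objects, and are no longer scissors congruence problems. The same is true in the later and more general setting of assemblers \cite[Theorem C]{Z3}. Non-simplicial models are known in special cases: for the cofiber of the inclusion of a sieve with complements \cite[Theorem D]{Z3}, and for the homotopy orbits of a group action \cite[Theorem 1.1]{BGMMZ}. The difficulty in general is that any two decompositions of a polytope must have a common refinement. One therefore cannot impose a relation $f(A)=g(A)$ by declaring that $A$ is covered both by $f(A)$ and by $g(A)$.

Our first result removes the simplicial direction, with no hypothesis on the morphism.

\begin{theorem}\label{thm:colim}
For every polytope functor $g:\C\to\D$ there is a functorial inclusion of $\D$ into a polytope complex $\D/g$ such that
\[K(\C)\xrightarrow{K(g)}K(\D)\longrightarrow K(\D/g)\]
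is a cofiber sequence. Moreover, there is a functor $R$ from simplicial polytope complexes to polytope complexes with a natural equivalence $K(R\C_\bullet)\simeq K(\C_\bullet)$. Consequently deloopings, cofibers and all other homotopy colimits of diagrams of (simplicial) polytope complexes are represented functorially by polytope complexes. The same holds for assemblers.
\end{theorem}

Informally, $\D/g$ is obtained from $\D$ by adjoining polytopes $A_0,A_1,\ldots$ for each polytope $A$ of $\C$, with the self-similar decompositions
\[A_0=A_0\sqcup A_0\sqcup g(A),\qquad A_n=A_n\sqcup A_{n-1}\quad(n\geq1).\]
See sections \ref{sec:cyl}--\ref{sec:real} for the details.

In \cite{Z2} the delooping formula is used to model each sphere by a simplicial polytope complex. With theorem \ref{thm:colim} we can determine the entire homotopy theory.

\begin{theorem}\label{thm:main}
$K$-theory induces an equivalence of $\infty$-categories
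\[\Poly[K\text{-equivalences}^{-1}]\ \simeq\ \Sp_{\geq0}.\]
The same holds for assemblers, for closed assemblers, and for simplicial objects in any of these three categories. In particular, every connective spectrum is the $K$-theory of a polytope complex.
\end{theorem}

See section \ref{sec:spectra} for the proof.

The polytope complexes produced in this way are abstract, whereas a classical scissors congruence problem comes from a group acting on a space. If $G$ acts on the Cantor set $X$, let $K(X,G)$ be the $K$-theory of the clopen subsets of $X$, moved around by $G$. For countable $G$ this spectrum is connective and has countable homotopy groups. There are no other restrictions, even for free minimal actions.

\begin{theorem}\label{thm:cantor}
Let $E$ be a connective spectrum with countable homotopy groups and let $\epsilon\in\pi_0E$. There is a free minimal action of a countable torsion-free group $G$ on the Cantor set $X$, together with an equivalence $E\simeq K(X,G)$ taking $\epsilon$ to $[X]$.
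\end{theorem}

\begin{corollary}\label{cor:homology}
Every sequence of countable abelian groups is $(H_q(G;C(X,\Z)))_{q\geq0}$ for some free minimal action of a countable group on the Cantor set. Every connected infinite loop space with countable homotopy groups has the integral homology of the topological full group of such an action.
\end{corollary}

See sections \ref{sec:actions} and \ref{sec:cantor} for the proofs. We make no claim that $G$ is finitely generated or that the action is amenable.

Theorem \ref{thm:main} is an analogue of Thomason's theorem for symmetric monoidal categories \cite{Th,Man}, and the lax $\Gamma$-categories of section \ref{sec:spectra} are taken from that setting. There are related results for dendroidal sets \cite{BN}, stable $\infty$-categories \cite{RSW} and Waldhausen categories \cite{CC}; none of these structures has a common refinement axiom. The closest result to theorem \ref{thm:cantor} that we know is due to Ma, Wu, Wu and Zhao \cite[Theorem A]{MWWZ}. They realize the homology of any connected countable complex (so that $H_0=\Z$) by an effective minimal ample groupoid. Theorem \ref{thm:cantor} prescribes the whole spectrum, allows any countable $H_0$, and gives the groupoid of a free action.

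Two of our devices are borrowed. The computation in section \ref{sec:cofiber} is patterned on those for shifts of finite type \cite{Mat} and Higman--Thompson groups \cite{SW}, and the use of an infinite graph to prescribe a kernel and cokernel independently is familiar from graph $C^*$-algebras \cite{Szy}. The use of acyclic groups to remove unwanted homology goes back to \cite{KT,BDH}.

The paper is arranged as follows. Section 2 fixes notation and recalls assemblers and polytope complexes. Section 3 constructs a double mapping cylinder, and section 4 computes its $K$-theory. Section 5 iterates the construction to prove the first theorem, and section 6 proves the second. Sections 7 and 8 prove the third. Two technical lemmas are proved in the appendices.

\section{Preliminaries}

\subsection{Notation}

Spaces and spectra are regarded as objects of $\infty$-categories, so their colimits are homotopy colimits. We write $|\mathcal I|$ for the classifying space of a category, and $\N=\{0,1,\ldots\}$. A functor is \textsl{cofinal} if restriction along it preserves colimits. A \textsl{$K$-equivalence} is a morphism inducing an equivalence on $K$-theory. For a simplicial object, $K(\C_\bullet)=\colim_{\Delta^\op}K(\C_n)$.

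\subsection{The $K$-theory of an assembler}

We recall the definitions from \cite{Z3}. Two morphisms with the same target are \textsl{disjoint} if their pullback is initial. In a Grothendieck site, a \textsl{cover} will mean a finite, pairwise disjoint covering family. An \textsl{assembler} is a small site in which there is a unique initial object $\initial$, covered by the empty family, all morphisms are monic, and any two covers of an object have a common refinement which is a cover. No other object maps to $\initial$. Morphisms out of $\initial$ affect neither covering nor disjointness, and we drop them from families without comment.

A morphism of assemblers is a functor preserving $\initial$, covering families and disjointness. These form a category $\Asm$. An assembler is \textsl{closed} if it has all pullbacks, and $\cAsm$ is the category of closed assemblers and pullback-preserving morphisms. In both categories the coproduct is the wedge, which identifies the initial objects.

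The category $\W(\C)$ has as objects the finite sequences of noninitial objects of $\C$. A morphism $(A_i)_{i\in I}\to(B_j)_{j\in J}$ is a function $f:I\to J$ together with morphisms $A_i\to B_{f(i)}$ which form a cover of each $B_j$. Concatenation makes $\W(\C)$ symmetric monoidal, and $K(\C)$ is the group completion of $|\W(\C)|$. Equivalently, it is the spectrum of the special $\Gamma$-space $n_+\mapsto|\W(\C^{\vee n})|$. The functor $K$ preserves wedges, and it takes filtered unions of the categories $\W$ to colimits. The $K$-theory of the assembler $\initial\to *$ is the sphere spectrum.

We will use d\'evissage \cite[Theorem B]{Z3}: \textsl{if $\D\subseteq\C$ is a full subassembler with the induced covers, and every object of $\C$ has a cover by objects of $\D$, then the inclusion is a $K$-equivalence.}

Let $S$ be a presheaf of sets on the noninitial objects of $\C$. Let $\C_S$ be its category of elements, with an initial object adjoined. The slice of $\C_S$ over $(A,s)$ is isomorphic to $\C/A$, so $\C_S$ inherits the structure of an assembler. This construction takes disjoint unions of presheaves to wedges.

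\begin{lemma}\label{lem:presheaf}
If $S_\bullet$ is a simplicial presheaf whose values are weakly contractible, then $K(\C_{S_\bullet})\to K(\C)$ is an equivalence.
\end{lemma}

\begin{proof}
A $k$-simplex in the nerve of $\W(\C_S)$ is a chain $w_0\to\cdots\to w_k=(A_i)_{i\in I}$ in $\W(\C)$ together with an element of $\prod_iS(A_i)$. Each $\prod_iS_\bullet(A_i)$ is contractible, so $\colim_n|\W(\C_{S_n})|\simeq|\W(\C)|$. Geometric realizations of $E_\infty$-spaces are computed on underlying spaces, and group completion preserves them.
\end{proof}

\subsection{Polytope complexes}

A polytope complex \cite{Z1} is a double category which is horizontally a groupoid, and vertically a preorder with pullbacks, an initial object and a topology. Horizontal morphisms can be restricted along vertical ones, compatibly with the topology. We read this axiom strictly: a horizontal morphism and a vertical morphism with the same target lie in exactly one square. We also assume that $\initial$ is covered by the empty family and has no nontrivial horizontal automorphisms; this has no effect on $K$-theory.

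The formal composites $vh$ of a horizontal morphism $h$ followed by a vertical morphism $v$ are then the morphisms of a closed assembler $U\C$. In this way a polytope complex is the same thing as a closed assembler with two subcategories containing all objects, a horizontal groupoid and a vertical preorder, such that each morphism factors uniquely as $vh$. (For the converse, note that by uniqueness $u$ is vertical whenever $v$ and $vu$ are. Hence the vertical preorder inherits pullbacks and the topology.) A polytope functor is a morphism of closed assemblers preserving both subcategories. We write $\Poly$ for the resulting category.

In \cite{Z1,Z2} the $K$-theory of $\C$ is defined using a Waldhausen category $\SC(\C)$. It agrees naturally with $K(U\C)$. Indeed, $w\SC(\C)$ is by definition equivalent to $\W(U\C)^\op$. The natural map from Segal's construction to Waldhausen's \cite[\S1.8]{Wal} is given on first spaces by the functors $w\SC(\C^{\vee n})\to wS_n\SC(\C)$. By \cite[\S6]{Z2} the target has the homotopy type of $w\SC(s_n\C)$ for a certain polytope complex $s_n\C$, and by \cite[\S8]{Z2} the inclusion $\C^{\vee n}\to s_n\C$ induces an equivalence on $|w\SC(-)|$.

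The paper \cite{Z2} also allows Kleisli morphisms for a thickening monad, whose unit is a $K$-equivalence \cite[\S3]{Z2}. By the triangle identity the counit of the Kleisli adjunction is a $K$-equivalence as well. Thus thickening replaces any diagram of Kleisli morphisms by a naturally $K$-equivalent diagram of polytope functors, and the two categories have the same localization. We may therefore work with polytope functors only.

\begin{lemma}\label{lem:polyasm}
$U:\Poly\to\cAsm$ becomes an equivalence after inverting $K$-equivalences.
\end{lemma}

\begin{proof}
For a closed assembler $\C$, let $\C^\natural$ have as objects $\initial$ and the morphisms $a:A\to P$ with $A\neq\initial$. A morphism from $a$ to $a':A'\to P'$ is any morphism $u:A\to A'$ of $\C$. Call it horizontal if $u$ is an identity, and vertical if $P=P'$ and $a'u=a$. Then $u$ factors uniquely as $a\to a'u\to a'$, so $\C^\natural$ is a polytope complex. Taking sources gives a natural equivalence of sites $U\C^\natural\to\C$.

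If $\D$ is a polytope complex, write each object of $(U\D)^\natural$ as $a=v_ah_a$. Send $a$ to the source of $v_a$, and $u:a\to a'$ to $h_{a'}uh_a^{-1}$. This is a natural polytope functor $(U\D)^\natural\to\D$ which is an equivalence on underlying sites. Thus $\natural$ is inverse to $U$ up to natural $K$-equivalences.
\end{proof}

From now on $\A$ denotes any one of $\Asm$, $\cAsm$ and $\Poly$.

\section{Cylinders}\label{sec:cyl}

Fix a span of assemblers $\D\xleftarrow{f}\C\xrightarrow{g}\E$. Let $\Lambda$ be the directed graph with \textsl{inner} vertices $x_0,x_1,\ldots$, two \textsl{terminal} vertices $y$ and $z$, and the following edges:
\begin{itemize}
\item two loops at $x_0$;
\item for each $n\geq1$, one loop at $x_n$ and one edge $x_n\to x_{n-1}$;
\item one edge $x_0\to y$ and one edge $x_1\to z$.
\end{itemize}
Put $\C_{x_n}=\C$, $\C_y=\D$ and $\C_z=\E$. Label the last two edges by $f$ and $g$, and all others by $1_\C$. A directed path $p$ from $v$ to $w$ then gives a morphism $p_*:\C_v\to\C_w$. We write $|p|$ for its length, and $pq$ for $p$ followed by $q$. For an infinite path $\xi$ we put $\xi_*=1_\C$. A path is \textsl{maximal} if it is infinite or ends at a terminal vertex. Let $\mathrm{Fr}_n(v)$ be the finite set of paths from $v$ which either have length $n$, or are shorter and maximal.

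\begin{definition}
The \textsl{cylinder} $M=M(\D\leftarrow\C\to\E)$ has an initial object $\initial$, and an object $(v,A)$ for each vertex $v$ and each noninitial $A\in\C_v$. A morphism $(w,B)\to(v,A)$ is a pair $(p,u)$, where $p$ is a path from $v$ to $w$ and $u:B\to p_*A$. Composition is given by
\[(p,u)\circ(q,u')=(pq,\ q_*(u)\circ u').\]
Given a family of morphisms to $(v,A)$ and a finite or infinite path $r$ from $v$, the \textsl{restriction} of the family to $r$ consists of the morphisms $q_*u$, with target $r_*A$, where $(p,u)$ is in the family and $r=pq$. A family is a covering family if its restriction to every maximal path from $v$ is one.
\end{definition}

The vertices $y$ and $z$ give the \textsl{left end} $\D\to M$ and the \textsl{right end} $\E\to M$.

\begin{lemma}\label{lem:cyl}
$M$ is an assembler, functorial in the span, and the two ends are inclusions of sieves with the induced topology. The construction restricts to $\cAsm$. If $\{(p_i,u_i)\}$ is a finite family of morphisms to $(v,A)$ and $n\geq|p_i|$ for all $i$, then the family is covering (resp.\ disjoint) if and only if its restriction to every $r\in\mathrm{Fr}_n(v)$ is.
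\end{lemma}

The proof is a verification of the axioms, and is given in appendix \ref{app:cyl}.

For a span of polytope complexes we replace $M$ by the equivalent category whose noninitial objects are the pairs $(p,A)$, where $p$ is a finite path ending at some vertex $v$ and $(v,A)\in M$. The morphisms are those between the corresponding objects of $M$. Call $(q,u):(p',B)\to(p,A)$ horizontal if $q$ is trivial and $u$ is horizontal, and vertical if $p'=pq$ and $u$ is vertical. If $u$ factors as a horizontal morphism $B\to B'$ followed by a vertical one, then $(q,u)$ factors in the same way through $(pq,B')$, and uniquely so. This gives a polytope complex, with its ends at the trivial paths $y$ and $z$. Thus for each choice of $\A$ we have a functor $M$ from spans in $\A$ to $\A$.

\section{Cofibers}\label{sec:cofiber}

In this section we show that the cylinder represents the homotopy pushout. It suffices to treat assemblers.

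\begin{lemma}\label{lem:ends} $\hbox{ }$
\begin{enumerate}
\item If $g$ is a $K$-equivalence then so is the left end. If $f$ is a $K$-equivalence then so is the right end.
\item $K$ takes the following square to a pushout:
\[\begin{array}{ccc}
M(\C=\C=\C)&\longrightarrow&M(\C=\C\to\E)\\
\downarrow&&\downarrow\\
M(\D\leftarrow\C=\C)&\longrightarrow&M(\D\leftarrow\C\to\E).
\end{array}\]
\end{enumerate}
\end{lemma}

\begin{proof}
A set with a self-map $\tau$ defines a presheaf on $M$, on which $(p,u)$ acts by $\tau^{|p|}$. Let $\tilde M=M_\N$, where $\tau(n)=n+1$. We write its objects as $(v,A,n)$ and call $n$ the \textsl{level}. The simplicial half-line is the pushout of
\[\N\times\Delta^1\longleftarrow\N\times\partial\Delta^1\xrightarrow{(1,\tau)}\N.\]
In each degree this is a pushout along the inclusion of a summand, so $S\mapsto K(M_S)$ preserves it. The half-line is contractible, so lemma \ref{lem:presheaf} gives a cofiber sequence, natural in the span,
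\begin{equation}\label{eq:torus}
K(\tilde M)\xrightarrow{1-\tau}K(\tilde M)\longrightarrow K(M).
\end{equation}

Let $\W_N\subseteq\W(\tilde M)$ be the full subcategory of sequences whose entries have level at most $N$. Let $\W_N'\subseteq\W_N$ be the full subcategory where, in addition, all entries at inner vertices have level exactly $N$. The morphisms of $\W'_N$ involve only trivial paths, so
\begin{equation}\label{eq:WN}
\W_N'\cong\W\Big(\bigvee_{v\text{ inner}}\C\ \vee\bigvee_{n=0}^N(\D\vee\E)\Big).
\end{equation}
By lemma \ref{lem:cyl}, the morphisms $(r,1_{r_*A})$ for $r\in\mathrm{Fr}_{N-n}(v)$ form a cover of $(v,A,n)$, and every cover by objects from $\W_N'$ factors uniquely through this one. Hence the inclusion $\W_N'\to\W_N$ has a right adjoint, and is a homotopy equivalence.

By \eqref{eq:WN}, the group completion of $|\W_N|$ is therefore naturally a wedge of copies of $K(\C)$, $K(\D)$ and $K(\E)$. Each of these three functors of the span takes the square in (2) to a pushout. Passing to the colimit over $N$ and using \eqref{eq:torus} proves (2).

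For (1), put $H'=\bigoplus_nK_*(\C)x_n$ and $H=H'\oplus K_*(\D)y\oplus K_*(\E)z$. Let $\iota:H'\to H$ be the inclusion, and define $\alpha:H'\to H$ by
\[\alpha(av)=\sum_{e:v\to w}e_*(a)\,w,\]
the sum being over edges. The inclusion $\W'_N\to\W_{N+1}$ receives a monoidal natural transformation from the functor to $\W'_{N+1}$ which expands each inner entry along its outgoing edges. So the transition maps of the colimit are given by $\alpha$ on the inner summands, and we get an exact sequence of $\Z[\tau]$-modules
\[0\longrightarrow H'[\tau]\xrightarrow{\iota-\tau\alpha}H[\tau]\longrightarrow K_*(\tilde M)\longrightarrow0.\]
(For injectivity, look at the term of lowest degree.) By the snake lemma, the kernel and cokernel of $1-\tau$ on $K_*(\tilde M)$ are those of $\alpha-\iota:H'\to H$. From the definition of $\Lambda$,
\[(\alpha-\iota)\Big(\sum_na_nx_n\Big)=(a_0+a_1)x_0+\sum_{n\geq2}a_nx_{n-1}+f_*(a_0)y+g_*(a_1)z.\]
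Its kernel and cokernel are those of $(f_*,-g_*):K_*(\C)\to K_*(\D)\oplus K_*(\E)$. Thus \eqref{eq:torus} gives exact sequences
\[0\longrightarrow\coker(f_*,-g_*)_q\longrightarrow K_q(M)\longrightarrow\ker(f_*,-g_*)_{q-1}\longrightarrow0\]
in which the first map is induced by the two ends. This proves (1).
\end{proof}

\begin{proposition}\label{prop:pushout}
There is an equivalence
\[KM(\D\leftarrow\C\to\E)\simeq K(\D)\amalg_{K(\C)}K(\E),\]
natural in the span, which identifies the left end with the canonical map from $K(\D)$.
\end{proposition}

\begin{proof}
Write $I\C=M(\C=\C=\C)$. We have a strictly commutative diagram, natural in the span,
\[\begin{array}{ccccc}
M(\D\leftarrow\C=\C)&\longleftarrow&I\C&\longrightarrow&M(\C=\C\to\E)\\
\downarrow&&\Vert&&\downarrow\\
I\D&\longleftarrow&I\C&\longrightarrow&I\E\\
\uparrow&&\uparrow&&\uparrow\\
\D&\longleftarrow&\C&\longrightarrow&\E.
\end{array}\]
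The upward maps are left ends. The downward maps are induced by $(1,f,f)$ and $(g,g,1)$, and are compatible with the left end $\D$ and the right end $\E$, respectively. By lemma \ref{lem:ends}(1) all vertical maps are $K$-equivalences. By lemma \ref{lem:ends}(2) the pushout of the $K$-theory of the top row is $KM(\D\leftarrow\C\to\E)$. The last assertion holds because $\D\to I\D$ factors through the left end of $M(\D\leftarrow\C=\C)$.
\end{proof}

\begin{corollary}\label{cor:cofiber}
For $g:\C\to\D$ in $\A$, let $\D/g=M(\D\xleftarrow{g}\C\to\{\initial\})$. Then $K(\C)\to K(\D)\to K(\D/g)$ is a cofiber sequence. In particular, $\sigma\C=M(\{\initial\}\leftarrow\C\to\{\initial\})$ satisfies $\Omega K(\sigma\C)\simeq K(\C)$.
\end{corollary}

\section{Realization}\label{sec:real}

We now obtain geometric realizations by iterating the cylinder. Let $J$ be the poset $0\leftarrow m\to1$. Include $J^{n-1}$ in $J^n$ by appending $0$, and let $J^\infty$ be the union. For a diagram $D:J^n\to\A$ put $M^0D=D$ and
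\[M^nD=M\big(M^{n-1}D(-,0)\longleftarrow M^{n-1}D(-,m)\longrightarrow M^{n-1}D(-,1)\big).\]
For $D:J^\infty\to\A$, let $M^\infty D$ be the union of the $M^n(D|_{J^n})$ along the left ends. It is an object of $\A$, since the left ends induce equivalences on all slices and preserve their topologies. By induction from proposition \ref{prop:pushout} we have natural equivalences $KM^nD\simeq\colim_{J^n}KD$, compatible with the left ends. Hence
\begin{equation}\label{eq:Minfty}
KM^\infty D\simeq\colim_{J^\infty}KD
\end{equation}
naturally in $D$, and the inclusion of $D(0,0,\ldots)$ induces the canonical map.

Let $Q$ be the poset of finite nonempty subsets of $\N$. Each of these is totally ordered, which gives a functor $Q\to\Delta$. For $x=(x_1,x_2,\ldots)\in J^\infty$ let $t$ be the largest index with $x_t=1$, or $t=0$ if there is none, and put
\[\varphi(x)=\{t\}\cup\{i>t\mid x_i=m\}.\]
Changing an entry $m$ to $0$ or $1$ can only shrink this set, so $\varphi$ is a functor $J^\infty\to Q^\op$.

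\begin{lemma}\label{lem:cofinal}
The functors $J^\infty\to Q^\op$ and $Q^\op\to\Delta^\op$ are cofinal.
\end{lemma}

\begin{proof}
By \cite[Lemma 1.2.4.17]{HA}, the functor from the opposite of the poset of nonempty subsets of $\{0,\ldots,n\}$ to $\Delta_{\leq n}^\op$ is cofinal. The second claim follows by taking the union over $n$.

For the first we must show that $P_S=\{x\mid\varphi(x)\subseteq S\}$ is contractible for each $S\in Q$. Let $s=\max S$. The last index at which $x$ is nonzero lies in $\varphi(x)$, so $P_S\subseteq J^s$. If $s=0$ this is a point. Otherwise
\[P_S=\big(P'\times\{0,m\}\big)\cup\big(J^{s-1}\times\{1\}\big),\qquad P'=P_S\cap J^{s-1}.\]
First change a last coordinate $0$ to $m$, and then change a last coordinate $m$ to $1$. Each step is an order-preserving retraction comparable with the identity. So $|P_S|\simeq|J^{s-1}|$, which is contractible.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:colim}]
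The cofiber is given by corollary \ref{cor:cofiber}. For a simplicial object $\C_\bullet$ of $\A$, let $R\C_\bullet$ be $M^\infty$ of the composite $J^\infty\to\Delta^\op\to\A$. By \eqref{eq:Minfty} and lemma \ref{lem:cofinal}, $K(R\C_\bullet)\simeq K(\C_\bullet)$ naturally. Finally, given a small diagram $D:\mathcal I\to\A$, apply $R$ to the simplicial replacement $[n]\mapsto\bigvee_{i_0\to\cdots\to i_n}D(i_0)$. The result has $K$-theory $\colim_{\mathcal I}KD$. For a diagram of simplicial objects, first apply $R$ objectwise.
\end{proof}

Note that if $\C$ is regarded as a constant simplicial object, the natural inclusion $\C\to R\C$ is a $K$-equivalence.

\begin{corollary}\label{cor:const}
Every simplicial object $\C_\bullet$ of $\A$ is connected to the constant object $R\C_\bullet$ by a natural zigzag of $K$-equivalences.
\end{corollary}

\begin{proof}
Let $D_{p,q}=\C_{[p]*[q]}$, where $*$ is the join. The augmented simplicial objects $D_{\bullet,q}\to\C_q$ and $D_{p,\bullet}\to\C_p$ have extra degeneracies. Consider the maps of simplicial objects in $q$
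\[\C_q\longrightarrow R(\C_q)\longleftarrow R(D_{\bullet,q})\longrightarrow R\C_\bullet.\]
The first two are $K$-equivalences for each $q$. The third induces $\colim_{p,q}K(D_{p,q})\to\colim_pK(\C_p)$, which is an equivalence.
\end{proof}

\section{Connective Spectra}\label{sec:spectra}

In this section we construct an inverse to $K$. By lemma \ref{lem:polyasm} and corollary \ref{cor:const} it suffices to prove theorem \ref{thm:main} for $\Asm$ and $\cAsm$, so let $\A$ be one of these.

Let $\Fin$ be the category of the pointed sets $n_+$, and let $\Theta=\Fin^\op\times\Delta$. A presheaf of sets on $\Theta$ is a functor from $\Fin$ to simplicial sets. We use Segal's theorem \cite{Seg,BF} in the following form: \textsl{the functor $E\mapsto(n_+\mapsto\Omega^\infty(n_+\wedge E))$ embeds $\Sp_{\geq0}$ fully faithfully in the functors from $\Fin$ to spaces, and it has a left adjoint $L$ which takes a special $\Gamma$-space to its associated spectrum.} Thus $L$ preserves objectwise homotopy colimits, and exhibits $\Sp_{\geq0}$ as the localization of the category of presheaves on $\Theta$ at the $L$-equivalences.

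\begin{definition}
Let $\B_{n,k}$ be the poset of pairs $(U,i)$, where $U$ is a nonempty subset of $\{1,\ldots,n\}$ and $0\leq i\leq k$, with the product order and with an initial object adjoined. A family $\{(U_\alpha,i_\alpha)\to(U,i)\}$ is covering if $\bigcup U_\alpha=U$. Taking preimages in $U$ and images in $i$ makes $\theta\mapsto\B_\theta$ a functor $\Theta\to\cAsm$.

For $\C\in\A$, define $\C^\oplus$ in the same way as $\W(\C)$, except that the components of a morphism over each $B_j$ need only be disjoint. A family of morphisms to $(B_j)_j$ is covering if, for each $j$, its components over $B_j$ form a covering family.
\end{definition}

In $\C^\oplus$ the empty sequence is initial, and disjointness and common refinements are found entry by entry. Morphisms are monic because their components are monic and disjoint. If $\C$ is closed, the pullback of $(A_i)\to(C_l)\leftarrow(B_j)$ is the sequence of the noninitial objects $A_i\times_{C_l}B_j$. So $\C\mapsto\C^\oplus$ is a functor $\A\to\A$, and the one-term sequences give a natural morphism $\eta:\C\to\C^\oplus$. Define a presheaf on $\Theta$ by
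\[(N\C)(\theta)=\A(\B_\theta,\C^\oplus).\]
Let $\kappa:N\C\to N(\C^\oplus)$ be composition with $\eta:\C^\oplus\to(\C^\oplus)^\oplus$.

\begin{lemma}\label{lem:N}
There is a natural equivalence $K(\C)\simeq LN\C$. Moreover, $\eta$ is a $K$-equivalence and $\kappa$ is an $L$-equivalence.
\end{lemma}

\begin{proof}
The simplicial set $(N\C)(n_+)$ is the nerve of a category $\cN_n$. Its objects are the morphisms $a:\B_{n,0}\to\C^\oplus$ in $\A$, which we write as $U\mapsto a(U)$. Its morphisms are the natural transformations whose components lie in $\W(\C)$; when $\A=\cAsm$ the naturality squares must also be pullbacks.

An object of $\W(\C^{\vee n})$ is a sequence in $\C$ whose entries are colored by $1,\ldots,n$. Letting $a(U)$ be the subsequence with colors in $U$ defines a functor $\lambda:\W(\C^{\vee n})\to\cN_n$, strictly natural in $n_+$ and in $\C$. In the other direction, let $\rho(a)$ be the concatenation of the sequences $a(\{u\})$, with $a(\{u\})$ colored by $u$. Then $\rho\lambda\cong1$. The covers $\coprod_{u\in U}a(\{u\})\to a(U)$ give a natural transformation $\lambda\rho\to1$. In the closed case their naturality squares are pullbacks, because $a(\{u\})$ is disjoint from $a(U)$ when $u\notin U$. So $\lambda$ is an objectwise equivalence of $\Gamma$-spaces, which proves the first claim.

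Let $\nu:\W(\C^\oplus)\to\W(\C)$ be concatenation. At $1_+$, the map $\kappa$ is the functor $\W(\C)\to\W(\C^\oplus)$ which regards a nonempty sequence as a single entry. We have $\nu\kappa=1$ and a natural transformation $1\to\kappa\nu$, so $\kappa$ and $\nu$ are inverse homotopy equivalences. Both $\Gamma$-spaces are special, so $\kappa$ is an objectwise equivalence. As $\nu\circ\W(\eta)=1$, the morphism $\eta$ is a $K$-equivalence.
\end{proof}

Let $h_\theta$ be the presheaf represented by $\theta$.

\begin{lemma}\label{lem:rep}
The map $h_\theta\to N\B_\theta$ given by $\eta$ is an $L$-equivalence.
\end{lemma}

\begin{proof}
Let $\theta=(n_+,[k])$. By adjunction $Lh_\theta$ corepresents $E\mapsto(\Omega^\infty E)^n$. It is therefore a wedge of $n$ spheres, where the $u$-th is given by the characteristic function $n_+\to1_+$ of $u$ and the vertex $0\in[k]$. This sphere maps to the class of $(\{u\},0)$. By d\'evissage $K(\B_{n,k})$ is the wedge of spheres on exactly these classes.
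\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
For a presheaf $Z$ on $\Theta$ form the two bar constructions
\[\B_pZ=\bigvee\B_{\theta_0},\qquad h_pZ=\coprod h_{\theta_0},\]
both indexed by the chains $\theta_0\to\cdots\to\theta_p$ together with an element of $Z(\theta_p)$. We have natural maps
\[Z\longleftarrow h_\bullet Z\longrightarrow N(\B_\bullet Z).\]
The left map is the standard resolution by representable presheaves, so it is an objectwise equivalence after realization. The right map is an $L$-equivalence in each degree by lemma \ref{lem:rep}, since $L$ and $K$ preserve coproducts. Thus the functor $\Phi Z=R(\B_\bullet Z)$ satisfies
\begin{equation}\label{eq:Phi}
K\Phi Z\simeq K(\B_\bullet Z)\simeq LZ
\end{equation}
naturally in $Z$.

Now take $Z=N\C$. Evaluation gives a natural augmentation $\varepsilon:\B_\bullet N\C\to\C^\oplus$ in $\A$, and the two composites
\[h_\bullet N\C\longrightarrow N(\B_\bullet N\C)\xrightarrow{N\varepsilon}N(\C^\oplus)\qquad\text{and}\qquad h_\bullet N\C\longrightarrow N\C\xrightarrow{\ \kappa\ }N(\C^\oplus)\]
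are equal. So $\varepsilon$ is a $K$-equivalence by lemma \ref{lem:N}. We obtain a natural zigzag of $K$-equivalences
\[\Phi N\C\longrightarrow R(\C^\oplus)\longleftarrow\C^\oplus\longleftarrow\C.\]
After localizing, this zigzag shows that $\Phi$ has a right inverse, and \eqref{eq:Phi} shows that it has a left inverse. Hence $\Phi$ is an equivalence, and by \eqref{eq:Phi} so is $K$.
\end{proof}

\section{Group Actions}\label{sec:actions}

By a \textsl{Boolean ring} we mean a not necessarily unital one, or equivalently the ring $\mathfrak b$ of compact open subsets of a locally compact, totally disconnected Hausdorff space $X$. If $G$ acts on $\mathfrak b$ we get a polytope complex $\cP(\mathfrak b,G)$. Its vertical poset is $\mathfrak b$, and its horizontal morphisms are the $g:U\to gU$. A family of subsets of $U$ is covering if finitely many of them have union $U$. Equivariant homomorphisms induce polytope functors. We write $K(\mathfrak b,G)$ or $K(X,G)$ for the $K$-theory.

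\begin{lemma}\label{lem:homology}
The integral homology of the spectrum $K(X,G)$ is naturally isomorphic to $H_*(G;C_c(X,\Z))$.
\end{lemma}

\begin{proof}
We have $K(X,G)\simeq K(X,1)_{hG}$ naturally. This is \cite[Theorem 1.1]{BGMMZ}, and is also the case $S_\bullet=EG$ of lemma \ref{lem:presheaf}. By d\'evissage the $K$-theory of a finite Boolean ring is a wedge of spheres indexed by its atoms. Every Boolean ring is a filtered union of finite ones, so the homology of $K(X,1)$ is $C_c(X,\Z)$, concentrated in degree $0$.
\end{proof}

Our goal for this section is to realize spectra by such actions, with no control yet on the dynamics. Let $T$ be the universal cover of $\Lambda$. It is a directed tree, and its deck group $F$ is a countable free group.

\begin{lemma}\label{lem:spatial}
To a span $\mathfrak d\leftarrow\mathfrak c\to\mathfrak e$ of countable Boolean rings with $G$-action one can functorially assign a countable Boolean ring $\mathfrak m$ with a $(G\times F)$-action, and a natural $K$-equivalence of assemblers
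\[M\big(\cP(\mathfrak d,G)\leftarrow\cP(\mathfrak c,G)\to\cP(\mathfrak e,G)\big)\longrightarrow\cP(\mathfrak m,G\times F).\]
On the left end it is induced by a $G$-equivariant injection $\mathfrak d\to\mathfrak m$.
\end{lemma}

\begin{proof}
Each vertex $t$ of $T$ inherits a label $\mathfrak b_t\in\{\mathfrak c,\mathfrak d,\mathfrak e\}$. Let $\omega$ range over the terminal vertices of $T$ and the ends of directed rays, the latter labeled by $\mathfrak c$. For $A\in\mathfrak b_t$ define the \textsl{cell} $\cyl{t,A}\in\prod_\omega\mathfrak b_\omega$ as follows. Its component at $\omega$ is $\xi_*A$ if the geodesic $\xi$ from $t$ to $\omega$ is directed, and is $0$ otherwise. Let $\mathfrak m$ be the subring generated by the cells. The group $G$ acts on the components and $F$ permutes them.

We claim that each element of $\mathfrak m$ is a finite disjoint union of cells. For inner $t$ we have $\cyl{t,A}=\coprod_{e:t\to t'}\cyl{t',e_*A}$. Choose a height function on $T$ which increases by $1$ along each edge. If two vertices of a directed tree have a common descendant, then they have a first one, through which their directed paths to all the others pass. Given finitely many cells, choose $N$ larger than the heights of their vertices and of all first common descendants of pairs of these vertices. Expand each cell until every vertex is terminal or has height $N$. Any two of the resulting vertices are equal or have no common descendant. So the given cells lie in a finite direct sum of rings $\cyl{t,\mathfrak b_t}$, and the claim follows.

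Next, for $B\neq0$ we have $\cyl{t',B}\subseteq\cyl{t,A}$ if and only if there is a directed path $p$ from $t$ to $t'$ with $B\subseteq p_*A$. Sufficiency is clear, and so is necessity when $t'$ is terminal. If $t'$ is inner, two directed rays leave it by different edges. The geodesics from $t$ to both of their ends must be directed, and at least one of these passes through $t'$.

Choose a lift $t_v$ of each vertex $v$ of $\Lambda$. For a path $p$ from $v$ to $w$, let $\gamma_p\in F$ carry $t_w$ to the endpoint of the lift of $p$ at $t_v$. By the previous paragraph,
\[(v,A)\longmapsto\cyl{t_v,A},\qquad(p,g)\longmapsto(g,\gamma_p)\]
is a full embedding. By lemma \ref{lem:cyl}, on both sides a finite family is covering, or disjoint, exactly when it is so in each component $\omega$. Every covering family of the cylinder has a finite covering subfamily. Indeed, the maximal paths from a vertex form a compact space, and a finite family which covers along one of them covers along all nearby ones. So the topologies agree, and d\'evissage finishes the proof.
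\end{proof}

\begin{proposition}\label{prop:lc}
Let $E$ be a connective spectrum with countable homotopy groups. Then $E\simeq K(\mathfrak b,\bigoplus_\N F)$ for an action of $\bigoplus_\N F$ on a countable Boolean ring $\mathfrak b$.
\end{proposition}

\begin{proof}
We have $E\simeq LZ$ for a countable presheaf $Z$ on $\Theta$. To see this, start with a $\Gamma$-space of Kan complexes modeling $n_+\mapsto\Omega^\infty(n_+\wedge E)$. Build a countable subfunctor in countably many steps by adding horn fillers, representatives of homotopy classes, and homotopies between representatives of the same class. Its inclusion is an objectwise equivalence.

Let $\mathcal I$ be the category of elements of $Z$. The projections $\B_{n,k}\to\B_{n,0}$ are natural $K$-equivalences, and $\B_{n,0}$ is the polytope complex of the Boolean ring of subsets of $\{1,\ldots,n\}$. By \eqref{eq:Phi} we therefore have a diagram $\beta$ of finite Boolean rings, indexed by the countable category $\mathcal I$, with $\colim K\beta\simeq E$.

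We may assume that $\mathcal I$ is a countable poset. Indeed, consider the poset of pairs $(S,\sigma)$, where $S\in Q$ and $\sigma:S\to\mathcal I$ is a functor, with arrows given by restriction to subsets. The colimit of $K\beta(\sigma(\min S))$ over this poset is the colimit over $Q^\op$ of the simplicial replacement of $K\beta$, which is $E$ by lemma \ref{lem:cofinal}.

Identify the underlying set of $\mathcal I$ with a subset of $\N$. For $S\in Q$, put $\beta'(S)=\beta(i)$ if $S$ is a chain in $\mathcal I$ with least element $i$, and $\beta'(S)=0$ if $S$ is not a chain in $\mathcal I$. This is a diagram on $Q^\op$, and $K\beta'$ is the left Kan extension of its restriction to the chains. The functor from chains to their least elements is cofinal, since the chains in $\mathcal I_{\geq i}$ form a contractible poset. Hence $\colim_{J^\infty}K\beta'\varphi\simeq E$ by lemma \ref{lem:cofinal}.

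Now repeat the construction of $M^\infty(\beta'\varphi)$, using lemma \ref{lem:spatial} in place of $M$. We get countable Boolean rings $\mathfrak b_n$ with $F^n$-actions, and equivariant injections $\mathfrak b_{n-1}\to\mathfrak b_n$. Proposition \ref{prop:pushout} gives compatible equivalences $K(\mathfrak b_n,F^n)\simeq\colim_{J^n}K\beta'\varphi$. Take $\mathfrak b=\bigcup\mathfrak b_n$.
\end{proof}

\section{The Cantor Set}\label{sec:cantor}

We now improve the dynamics. Each improvement adds a free summand to $H_0$, and we remove these summands afterwards by imposing relations.

\begin{definition}
A \textsl{system} $(X,G)$ is an action of a nontrivial countable torsion-free group on a nonempty, compact, metrizable, totally disconnected space. We write $C(X)=C(X,\Z)$ and $H_*(X,G)=H_*(G;C(X))$. An \textsl{extension} of $(X,G)$ is a system $(X',G')$ with $G\subseteq G'$, together with a continuous $G$-equivariant surjection $X'\to X$. We identify clopen subsets of $X$ with their preimages.

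A map of graded abelian groups is \textsl{neutral} if it is bijective in positive degrees, and injective with free cokernel in degree $0$. An extension is neutral if it induces a neutral map on $H_*$.
\end{definition}

A sequence of extensions has a limit $(\varprojlim X_n,\bigcup G_n)$, whose homology is the colimit of the $H_*(X_n,G_n)$. Finite and countable composites of neutral maps are neutral. Note that $C(X)$ is free abelian, as it is a sequential union of groups $\Z^n$ along split injections. Hence its subgroups are free as well. Note also that a torsion-free group acts freely on the set of its finite nonempty subsets.

\begin{lemma}\label{lem:displace}
Let $(X,G)$ be a system and $1\neq g\in G$. There is a neutral extension $(X',G)$ in which $g$ has no fixed point. Moreover, each nonempty clopen $V\subseteq X$ properly contains a clopen subset $V'$ of $X'$ whose class belongs to a basis of $H_0(X',G)/H_0(X,G)$.
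\end{lemma}

\begin{proof}
Fix an irrational $\vartheta\in(0,1)$. Let $\Sigma$ be the Sturmian space, that is, the Stone space of the Boolean algebra generated by the half-open arcs in $\mathbb R/\Z$ with endpoints in $\Z\vartheta$. Rotation by $\vartheta$ gives a homeomorphism $t$ of $\Sigma$ without fixed points. Let $I=[0,\vartheta)$. A function in $C(\Sigma)$ is determined up to a constant by its jumps, which sum to zero. It follows that $1$ and the indicator functions of the sets $t^nI$, $n\in\Z$, form a basis of $C(\Sigma)$.

Let $Y$ be the space of maps $y:G\to\Sigma$ satisfying $y(hg)=t^{-1}y(h)$, with $G$ acting by left translation. Evaluation at $1$ intertwines $g$ and $t$, so $g$ has no fixed point in $Y$. Let $e_h$ be the indicator function of $\{y\mid y(h)\in I\}$. As $Y\cong\Sigma^{G/\langle g\rangle}$, a basis of $C(Y)$ is given by the products $\prod_{h\in S}e_h$, where $S\subseteq G$ is finite and meets each left coset of $\langle g\rangle$ at most once. So $C(Y)$ is the sum of the constants and a free $\Z G$-module.

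Put $X'=X\times Y$. Then $C(X')$ is the sum of $C(X)$ and copies of the free module $C(X)\otimes\Z G$, so the extension is neutral. Let $V'$ have indicator function $1_V\otimes e_1$. Its class is the element $1_V$ of a summand $C(X)$ of the cokernel on $H_0$. The functions vanishing at a chosen point of $V$ form a free complement to $\Z1_V$.
\end{proof}

To impose relations we use a free product of systems.

\begin{lemma}\label{lem:amalgam}
Let $(X,G)$ and $(Y,A)$ be systems with continuous surjections $X\to P\leftarrow Y$ onto a finite set, and let $G'=G*A$. There is a system $(X',G')$ extending both, on which the two maps to $P$ agree, with an exact sequence of $\Z G'$-modules
\[0\to\Z G'\otimes\Z^P\to\big(\Z G'\otimes_GC(X)\big)\oplus\big(\Z G'\otimes_AC(Y)\big)\to C(X')\to\mathcal F\to0\]
in which $\mathcal F$ is free. The first map is the difference of the two pullbacks.
\end{lemma}

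The proof is given in appendix \ref{app:amalgam}. We will also use that Higman's group is nontrivial, countable, torsion-free and acyclic \cite{DV}.

\begin{lemma}\label{lem:glue}
Let $U,V$ be disjoint nonempty clopen sets in a system $(X,G)$, with $U\cup V\neq X$. Suppose that $c=[U]-[V]$ has infinite order in $H_0(X,G)$. Then there is an extension $(X',G')$ such that $aU=V$ for some $a\in G'$, and such that $H_*(X,G)/\Z c\to H_*(X',G')$ is neutral.
\end{lemma}

\begin{proof}
Let $A$ be Higman's group and fix $1\neq a\in A$. Let $Y$ be the space of subsets $S\subseteq A$ with $S\cap Sa=\emptyset$, with $A$ acting by left translation. Let $e_h$ be the indicator function of $\{S\mid h\in S\}$. The products $\prod_{h\in S}e_h$ for finite $S\in Y$ span $C(Y)$. They are independent, as one sees by evaluating them on the finite members of $Y$. So $C(Y)$ is the sum of the constants and a free $\Z A$-module. As $A$ is acyclic, $H_q(Y,A)=0$ for $q>0$, and $H_0(Y,A)$ is free with a basis containing $[1]$ and $[e_1]=[e_a]$.

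Let $P$ have three points. Map $X$ to $P$ by the partition into $U$, $V$ and the rest, and map $Y$ to $P$ by the partition $e_1$, $e_a$, $1-e_1-e_a$. Apply lemma \ref{lem:amalgam}. As $ae_1=e_a$, we have $aU=V$. The map $\Z^P\to H_0(Y,A)$ has free cokernel. Its kernel is generated by an element which maps to $c$ in $H_0(X,G)$, so $\Z^P\to H_0(X,G)\oplus H_0(Y,A)$ is injective. The module $\mathcal F$ splits off $C(X')$ and contributes a free abelian group in degree $0$ only. The conclusion now follows from the long exact sequence in homology and Shapiro's lemma.
\end{proof}

Call a system \textsl{good} if the action is free and if, for all disjoint nonempty clopen sets $U$ and $V$, some translate of $U$ lies in $V$. In a good system every proper clopen set $U$ can be moved into every nonempty clopen set $V$. (If $V\not\subseteq U$, shrink $V$; if $V\subseteq U$, first move $U$ into its complement.) The space is infinite because the action is free. It follows that the action is minimal and that $X$ has no isolated points, so $X$ is a Cantor set.

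\begin{proposition}\label{prop:good}
Every system has a good neutral extension.
\end{proposition}

\begin{proof}
Lemma \ref{lem:displace} removes the fixed points of any one element $g\neq1$. Given disjoint nonempty clopen sets $U$ and $V$, apply that lemma to obtain $V'\subsetneq V$, and then apply lemma \ref{lem:glue} to $U$ and $V'$. After the first step $H_0$ is the direct sum of $H_0(X,G)$, $\Z[V']$ and a free group. The relation $[V']=[U]$ eliminates the middle summand, so the composite extension is neutral. In it, a translate of $U$ lies in $V$.

Both properties persist in further extensions, and each system has only countably many group elements and clopen sets. We can therefore choose a sequence of neutral extensions in which every element and every pair that occurs at some stage is dealt with at a later stage. The limit is good.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $(X,G)$ be good and let $j:H_*\to H_*(X,G)$ be a neutral map of graded groups. Let $c_1,c_2,\ldots\in H_0(X,G)$ be lifts of a basis of its cokernel. There is an extension $(X',G')$ in which all $c_i$ vanish and for which $H_*\to H_*(X',G')$ is neutral.
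\end{lemma}

\begin{proof}
Write $c_i$ as a difference of two nonempty sums of classes of proper nonempty clopen sets. Move all of these sets into pairwise disjoint clopen sets which do not fill $X$. This gives $c_i=[U_i]-[V_i]$, with $U_i$ and $V_i$ as in lemma \ref{lem:glue}. Apply that lemma for $i=1,2,\ldots$ in turn. By induction, after $i$ steps the positive degree homology is unchanged, and in degree $0$ we have
\[j(H_0)\oplus\bigoplus_{l>i}\Z c_l\oplus F_1\oplus\cdots\oplus F_i\]
with each $F_l$ free abelian. In particular $c_{i+1}$ still has infinite order, so the induction continues. Pass to the limit.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:cantor}]
By proposition \ref{prop:lc}, $E\simeq K(Y,G_0)$, where $G_0=\bigoplus_\N F$ and $Y$ is locally compact and second countable. The free product of two copies of Higman's group is torsion-free and acyclic, and it contains $F$. Let $A\supseteq G_0$ be the direct sum of countably many copies of this free product; it is again torsion-free and acyclic. Let $X_0$ be the one-point compactification of $A\times_{G_0}Y$, where the added point is isolated if the space is already compact. Then
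\[C(X_0)=\Z\oplus\big(\Z A\otimes_{G_0}C_c(Y,\Z)\big).\]
By lemma \ref{lem:homology}, the map $E\simeq K(Y,G_0)\to K(X_0,A)$ is neutral on homology, and the cokernel is $\Z[X_0]$.

Now apply proposition \ref{prop:good} and lemma \ref{lem:kill} alternately, with $H_*=H_*(E;\Z)$. In the first application of the lemma take $c_1=[X_0]-\epsilon$, using $\pi_0E=H_0(E;\Z)$. Let $(X,G)$ be the limit. It is good, since it is a limit of good systems. At every stage the map from $H_*(E;\Z)$ is neutral, and each round annihilates the previous cokernel. So $E\to K(X,G)$ is a homology isomorphism of connective spectra, and hence an equivalence. As $c_1$ vanishes, it takes $\epsilon$ to $[X]$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:homology}]
For the first statement, take $E$ to be a wedge of suspensions of Moore spectra and use lemma \ref{lem:homology}.

For the second we use the following theorem of Li \cite[Theorem B]{Li}; see \cite{KLMMS} for a version for assemblers. If $\mathcal G$ is a minimal ample groupoid with comparison, whose unit space is locally compact Hausdorff without isolated points, then its topological full group has the homology of $\Omega_0^\infty K(\mathfrak B_{\mathcal G})$. Here $\mathfrak B_{\mathcal G}$ is the symmetric monoidal groupoid of finite sequences of compact open sets and compact open bisections between them.

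Let $\mathcal G=G\ltimes X$ for the good system constructed above. Every clopen set embeds in every nonempty clopen set by a bisection, so $\mathcal G$ has comparison. Consider the symmetric monoidal functor from the category $\W$ of this action to $\mathfrak B_{\mathcal G}$. Its comma category over any object is the preorder of decompositions of that object into translated pieces, which is cofiltered. So the functor is a homotopy equivalence by Quillen's Theorem A \cite{Q}, and $K(\mathfrak B_{\mathcal G})\simeq K(X,G)\simeq E$.
\end{proof}

\appendix

\section{Proof of lemma \ref{lem:cyl}}\label{app:cyl}

\textsl{Monomorphisms.} Suppose $(p,u)(q,h)=(p,u)(q',h')$. Then $pq=pq'$, so $q=q'$. As $q_*u$ is monic, $h=h'$.

\textsl{The topology.} Let $S$ be a sieve on $(v,A)$. If $(p,u)\in S$ then $(pq,q_*u)\in S$ for every finite $q$, so the restriction $S|\xi$ to a maximal path is a sieve on $\xi_*A$. If $S$ is generated by a family, then $S|\xi$ is generated by the restriction of that family. For $\alpha=(p,u):(w,B)\to(v,A)$ and a maximal path $\xi$ from $w$ we have
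\[(\alpha^*S)|\xi=(\xi_*u)^*(S|p\xi).\]
Hence covering sieves are stable under pullback. The maximal sieve clearly covers. Suppose that $S$ covers, and that $S'$ is a sieve such that $\alpha^*S'$ covers for all $\alpha\in S$. By the same formula, for each maximal $\xi$ from $v$ the sieve $S'|\xi$ pulls back to a covering sieve along every member of $S|\xi$. So $S'|\xi$ covers, and thus $S'$ does. We therefore have a Grothendieck topology. The only path from a terminal vertex is the trivial one, which gives the statement about the ends.

\textsl{Finite families.} Two morphisms are disjoint exactly when no noninitial object maps compatibly to both sources. If neither of $p,p'$ is a prefix of the other, then $(p,u)$ and $(p',u')$ are disjoint. If $p'=pq$, they are disjoint if and only if $q_*u$ and $u'$ are, because all of the functors $r_*$ preserve disjointness.

Now let $n\geq|p_i|$ for all $i$. Every maximal path from $v$ has the form $r\xi$ for a unique $r\in\mathrm{Fr}_n(v)$, and the restriction of the family to $r\xi$ is the image under $\xi_*$ of its restriction to $r$. Conversely, each inner vertex has a loop, so a path ending at an inner vertex can be extended to any length, finite or infinite, by edges labeled with the identity. These two observations give the stated criteria for covering and for disjointness.

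\textsl{Refinements.} Given two covers of $(v,A)$, take $n$ large. For each $r\in\mathrm{Fr}_n(v)$ choose a cover $\{d_{r,l}\}_l$ of $r_*A$ refining both restrictions. Then $\{(r,d_{r,l})\}_{r,l}$ is a cover refining both of the given ones. So $M$ is an assembler.

\textsl{Functoriality.} A map of spans $\psi$ sends $(v,A)$ to $(v,\psi A)$, or to $\initial$ if $\psi A=\initial$, and sends $(p,u)$ to $(p,\psi u)$. This is well defined because only $\initial$ maps to $\initial$. It commutes with restriction of families, so it preserves covering families and disjointness.

\textsl{Pullbacks.} Suppose that the span lies in $\cAsm$. Morphisms whose paths are not prefixes of one another have pullback $\initial$. Otherwise consider $(p,u):(w,B)\to(v,A)$ and $(pq,u'):(w',B')\to(v,A)$. A cone over them with noninitial vertex consists of a path $r$ from $w'$ and a cone over $r_*q_*u$ and $r_*u'$. As $r_*$ preserves pullbacks, the pullback is $(w',\,q_*B\times_{(pq)_*A}B')$, read as $\initial$ if the second entry is initial. This formula is preserved by maps of spans in $\cAsm$. \qed

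\section{Proof of lemma \ref{lem:amalgam}}\label{app:amalgam}

Consider the Bass--Serre tree of $G'$, with vertex set $G'/G\sqcup G'/A$ and edge set $G'$. Put $X_{hG}=hG\times_GX$ and $X_{hA}=hA\times_AY$. For each endpoint $v$ of the edge $h$ we have a surjection $X_v\to P$, sending $[h,x]$ to the image of $x$. For a subtree $\tau$ let $X_\tau\subseteq\prod_{v\in\tau}X_v$ be the closed set of tuples whose entries at the two ends of each edge have the same image in $P$. Let $X'$ be this space for the whole tree. The group $G'$ is torsion-free and acts on $X'$.

For each edge and each of its endpoints $v$, choose a section $P\to X_v$. We can do this $G'$-equivariantly, since $G'$ acts freely on edges. Using these sections, a point of $X_\tau$ extends outwards, one vertex at a time, to a point of $X'$. This gives a continuous section of $X'\to X_\tau$. Thus $(X',G')$ extends both systems, we may regard $C(X_\tau)$ as a subgroup of $C(X')$, and we have retractions $E_\tau:C(X')\to C(X_\tau)$. The group $C(X')$ is the union of the $C(X_\tau)$ for finite $\tau$.

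The first two terms of the sequence are $\bigoplus_{\text{edges}}\Z^P$ and $\bigoplus_vC(X_v)$. The map between them is injective, since every nonempty finite set of edges has a vertex lying on only one of them. Suppose that $\sum_{v\in\tau}f_v=0$ in $C(X')$, where $\tau$ is a finite subtree and $f_v\in C(X_v)$. If $\tau$ is a single vertex then $f_v=0$. Otherwise let $v$ be a leaf. In $X_\tau$ the coordinate at $v$ can be varied within its fiber over $P$ while all other coordinates stay fixed. So $f_v$ factors through $P$, and modulo the image of the first term it can be moved to the neighboring vertex. Exactness at the second term follows by induction.

It remains to show that $\mathcal F=C(X')/\sum_vC(X_v)$ is free. From now on $\sigma$ and $\tau$ denote finite subtrees with at least one edge. For a leaf $v$ of $\tau$, the operator $E_{\tau\smallsetminus v}$ acts on $C(X_\tau)$ by replacing the coordinate at $v$ with the chosen point of its fiber. These operators are commuting idempotents. Hence
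\[\Pi_\tau=\prod_{v\text{ a leaf of }\tau}(1-E_{\tau\smallsetminus v})\]
is a projection of $C(X_\tau)$ with kernel $\sum_vC(X_{\tau\smallsetminus v})$, the sum being over leaves. Its image $D_\tau$ consists of the functions which vanish whenever the coordinate at some leaf is a chosen point. By induction on the size of $\tau$, the groups $D_\tau$ generate $\mathcal F$.

We claim that $\Pi_\tau E_\tau$, which is the identity on $D_\tau$, annihilates every $C(X_w)$ and every $D_\sigma$ with $\sigma\neq\tau$.
\begin{itemize}
\item We have $E_\tau C(X_w)\subseteq C(X_{w'})$, where $w'$ is the vertex of $\tau$ nearest to $w$, and $\tau$ has a leaf other than $w'$.
\item If $\sigma\subsetneq\tau$, then $\sigma$ omits a leaf of $\tau$.
\item If $\sigma\not\subseteq\tau$, take a vertex of $\sigma$ as far as possible from $\tau$. It is a leaf of $\sigma$ lying outside $\tau$, and its edge in $\sigma$ leads towards $\tau$. The outward extension from $\tau$ puts a chosen point at this leaf, so $E_\tau D_\sigma=0$.
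\end{itemize}
Therefore $\mathcal F\cong\bigoplus_\tau D_\tau$, and $G'$ permutes the summands. The stabilizer of $\tau$ acts freely on its finitely many edges, so it is finite, and hence trivial. Each $D_\tau\subseteq C(X_\tau)$ is free abelian, so $\mathcal F$ is a free $\Z G'$-module. \qed

\end{document}
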